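# The 10/8 inequalities of the Seiberg–Witten Floer spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, to leading order, all the restrictions that relative Bauer–Furuta maps place on the intersection forms of spin four-manifolds with a given boundary. They are linear inequalities, given by a family of homology cobordism homomorphisms built from formal groups. None has a better slope than 10/8. We also show that no invariant of the Floer spectrum that is monotone under local maps satisfies a relative 11/8 inequality.

## 1. Introduction

### 1.1. Background

Manolescu [Man03, Man16] associated to a homology three-sphere $Y$ a spectrum $\operatorname{SWF}(Y)$ with an action of $G=\operatorname{Pin}(2)$. Lidman and Manolescu [LM18] identified its $S^1$-equivariant homology with monopole Floer homology. In particular, ordinary homology recovers the Frøyshov invariant. The purpose of this paper is to find out what all other cohomology theories say about intersection forms.

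Suppose $Y$ bounds a smooth spin four-manifold with form $p(-E_8)\oplus qH$, where $H$ is the hyperbolic plane and $p\ge0$. The relative Bauer–Furuta invariant is a stable $G$-map
$$S^{\frac p2\mathbb H}\longrightarrow \Sigma^{q\tilde{\mathbb R}}\operatorname{SWF}(Y)$$
that is the standard inclusion on $S^1$-fixed points. For any integers $p$ and $q\geq0$, we say that $(p,q)$ is *allowed* for $Y$ if a map of this kind exists.

For $Y=S^3$, Furuta [Fur01] used K-theory to show that allowed pairs with $p>0$ satisfy $q>p$. This is the 10/8 theorem. The 11/8 conjecture predicts $q\ge 3p/2$ for closed manifolds. Hopkins, Lin, Shi and Xu [HLSX22] found all the allowed pairs for $S^3$. That some of them violate the conjectured bound was known earlier [FKMM].

Bauer [Bau12] proposed to get around this by cutting the four-manifold along homology spheres. Relative 10/8 inequalities were proved by Manolescu [Man14], using a K-theoretic invariant $\kappa$, and by Lin [Lin15], using KO-theory. Certain decompositions of a hypothetical counterexample are excluded in [Man14, Hak26]. These invariants are not additive under connected sums. Dai, Sasahira and Stoffregen [DSS] computed $\kappa$ for some sums of Seifert spaces, and pointed to the lack of a Künneth formula as the difficulty.

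### 1.2. Results

Let $\mathbb L$ be the Lazard ring, and let $[m](x)\in\mathbb L[[x]]$ be the $m$-series of the universal formal group law. Consider valuations $v:\mathbb L[x]\to[0,\infty]$ with $v(x)=1$. Such a valuation comes from a formal group law over a real-valued valuation ring, together with a nonzero point $x$. It extends by continuity to $\mathbb L[[x]]$.

A *place* consists of such a valuation $v$ and one of the two subgroups $S^1$ and $C_4=\langle j\rangle$ of $G$. In the second case we require that $v([4](x))=\infty$, so that $x$ is a 4-torsion point. The *slope* of the place is
$$s_v=\infty\quad\text{for } S^1,\qquad s_v=\tfrac12\,v([2](x))\quad\text{for } C_4 .$$
We use the convention $\infty\cdot0=0$. Write $\Theta$ for the homology cobordism group, and set $\Sigma_h=\Sigma(2,4h-1,16h-5)$ for $h\ge1$.

**Theorem 1.2.1.** *Each place $v$ determines a homomorphism $\delta_v:\Theta\to\mathbb R$, with the following properties.*

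*(a) If $W$ is a smooth spin cobordism from $Y_0$ to $Y_1$, then*
$$\delta_v(Y_1)-\delta_v(Y_0)\ \ge\ -\sigma(W)/8-s_v\,b^+(W).$$

*(b) If $(p,q)$ is allowed for $Y$, then $p\le\delta_v(Y)+s_vq$ for all $v$. Conversely, if $p<\delta_v(Y)+s_vq$ for all $v$, then $(np,nq)$ is allowed for $\#^nY$ for some $n\ge1$.*

*(c) The set of slopes is exactly $[1,\infty]$. For every $v$,*
$$\delta_v(\Sigma(2,3,5))=1,\qquad \delta_v(\Sigma(2,3,7))=0,\qquad \delta_v(\Sigma_h)=\min(h,s_v).$$

The additive formal group gives the Frøyshov invariant. The formal group of connective K-theory gives, for each real $s\ge1$, a homomorphism of slope $s$. We denote it by $\Upsilon_s$. By (c), the homomorphisms $\Upsilon_1,\Upsilon_2,\dots$ are linearly independent.

Part (b) is asymptotic. At the level of $S^3$ we can give an exact statement. Recall that a *local map* is a stable $G$-map that is an equivalence on $S^1$-fixed points.

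**Theorem 1.2.2.** *Let $k\ge2$. The form $2k(-E_8)\oplus qH$ is realized by a smooth spin four-manifold whose boundary is a homology sphere $Y$ admitting a local map $\operatorname{SWF}(Y)\to\operatorname{SWF}(S^3)$ if and only if*
$$q\ge\begin{cases}2k+2,& k\equiv1,2,5,6\pmod 8,\\ 2k+3,& k\equiv 3,4,7\pmod 8,\\ 2k+4,&k\equiv0\pmod 8.\end{cases}$$
*The four-manifold can be taken simply connected, with boundary a sum of Brieskorn spheres.*

Call a real-valued function $f$ on oriented homology spheres *monotone* if $f(Y)\le f(Y')$ whenever there is a local map $\operatorname{SWF}(Y)\to\operatorname{SWF}(Y')$. The Frøyshov invariant and Manolescu's $\alpha,\beta,\gamma,\kappa$ are examples.

**Corollary 1.2.3.** *Let $f$ be monotone. Suppose there are constants $c$ and $C$ such that*
$$f(\partial W)\ge-\sigma(W)/8-c\,b^+(W)-C$$
*for every smooth spin $W$ bounded by a homology sphere. Then $c\ge1$.*

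The 11/8 conjecture corresponds to $c=2/3$.

**Corollary 1.2.4.** *Every monotone homomorphism $f:\Theta\to\mathbb R$ with $f(\Sigma(2,3,5))=1$ is a pointwise limit of convex combinations of the $\delta_v$. In particular, $f(\Sigma(2,3,7))=0$.*

The inequalities of slope greater than one have topological consequences of their own.

**Corollary 1.2.5.** *If a homology sphere in the class $\sum_h n_h[\Sigma_h]\in\Theta$ embeds smoothly in $\#^m(S^2\times S^2)$, then $m\ge |n_h|/(4h+1)$ for every $h$.*

We neither prove nor disprove the 11/8 conjecture. Our argument gives no bound on $n$ in Theorem 1.2.1(b), and it does not determine which of the $\delta_v$ coincide on $\Theta$. We do not know whether $Y$ in Theorem 1.2.2 can be chosen with local maps in both directions.

### 1.3. Outline and organization

Section 2 collects the input from gauge theory. The rest of the argument is homotopy theory.

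In Section 3 we show that a local map defined over a ring spectrum can be descended to the sphere after taking smash powers, at a controlled cost. With the nilpotence theorem, this reduces our problem to complex bordism. A closely related vanishing theorem, for filtered products of $MU$-null maps, appears in [OAI26]. The language of descent comes from [Mat18, MNN17].

In Section 4 we construct $\delta_v$ by changing coefficients to a valuation ring. Kronheimer and Mrowka [KM21] used such a change of coefficients in instanton homology. Here the Künneth formula fails for $C_4$, and the main point is that the failure is bounded over all smash powers.

In Section 5 we show that valuation rings detect everything. The argument is modeled on the descendability of $h$-covers, due to Bhatt and Scholze [BS17]. The conclusion is an analogue of Strassen's duality for asymptotic spectra [Str88].

In Section 6 we deduce the results stated above.

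### 1.4. Conventions

We use genuine equivariant spectra. We write $X^n$ for a smash power and $DX$ for the dual. The group $G$ acts on $\mathbb H$ by left multiplication and on $\tilde{\mathbb R}$ through the sign of $G/S^1$. Brieskorn spheres are oriented as boundaries of negative definite plumbings. Commutative and associative ring spectra are understood in the $E_\infty$ and $E_1$ sense.

## 2. Floer spectra and local maps

### 2.1. Sections

Let $T=S^{\infty\mathbb H}$, so that $T/S^0=\Sigma EG_+$. Let $\Gamma$ be a closed subgroup of $G$. A $\Gamma$-spectrum *of type SWF* is a finite $\Gamma$-spectrum $X$ with an equivalence $X\wedge T\simeq T$. This class contains the spheres $S^{k\mathbb H}$ for $k\in\mathbb Z$, and it is closed under smash products and duals. For $\Gamma=G$ the map $\pi_0^GS^0\to\pi_0^GT$ is an isomorphism, because $G$ has positive dimension. Hence two choices of equivalence differ by an automorphism of $X$.

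A map $X\to S^{q\tilde{\mathbb R}}\wedge X'$ has *level $q$* if, after smashing with $T$, it is induced by the inclusion $S^0\to S^{q\tilde{\mathbb R}}$. Maps of level zero are local maps.

Let $A$ be a $\Gamma$-ring spectrum. An *$A$-section* of $X$ is a class in $\pi_0^\Gamma(A\wedge X)$ that maps to $1\in\pi_0^\Gamma(A\wedge T)$. One exists if and only if the image
$$o_A(X)\in\pi_0^\Gamma(A\wedge X\wedge T/S^0)$$
of $1$ vanishes. Sections can be multiplied. For $A=S^0$ we just say *section*. Thus local maps $X\to X'$ are the sections of $DX\wedge X'$.

We call $X$ *$A$-positive* if $X^n\wedge S^{-\mathbb H}$ has an $A$-section for some $n\ge1$. The same then holds for all multiples of $n$.

**Remark 2.1.1.** In [Man14, Man16] only the representations $\mathbb R$, $\tilde{\mathbb R}$ and $\mathbb H$ are inverted. This does not affect the existence of maps of level $q$. After enough suspensions, the problem is to extend a given map from the $S^1$-fixed set of a finite complex to the whole complex. The obstruction is a map out of a free complex, and such maps do not depend on the universe [LMS86, II.2].

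### 2.2. Input from gauge theory

For a homology sphere $Y$, we have $\operatorname{SWF}(Y)=\Sigma^{r\mathbb H}X$. Here $X$ is a $G$-spectrum of type SWF, and the suspension by $r\in\frac12\mathbb Z$ is formal. Up to local maps in both directions, connected sum corresponds to smash product and orientation reversal to duality [Man16, Sto20].

A spin cobordism $W$ from $Y_0$ to $Y_1$ induces a map
$$\Sigma^{-\frac{\sigma(W)}{16}\mathbb H}\operatorname{SWF}(Y_0)\longrightarrow\Sigma^{b^+(W)\tilde{\mathbb R}}\operatorname{SWF}(Y_1)\tag{2.1}$$
of level $b^+(W)$; see [Man14]. If $b_1(W)>0$, one first does surgery on loops, which does not change $\sigma$ or $b^+$.

Let $X_h$ be the unreduced suspension of $G\times_{S^1}S(\mathbb C^h)$. It consists of two copies of $S^{h\mathbb C}$, glued along $S^0$ and exchanged by $j$. Projection to $G/S^1$ gives a map of level one,
$$\pi:X_h\to S^{\tilde{\mathbb R}}.$$
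We need the following local equivalences:
$$\operatorname{SWF}(\Sigma(2,3,5))\sim S^{\frac12\mathbb H},\qquad \operatorname{SWF}(\Sigma(2,3,7))\sim\Sigma^{-\frac12\mathbb H}X_1,\qquad \operatorname{SWF}(\Sigma_h)\sim X_h.\tag{2.2}$$

The first two are computed in [Man14, Section 5]. For the third we use [DSS, Theorem 1.2 and Section 7]. The Floer spectrum of a Brieskorn sphere is the lattice spectrum of its symmetric graded root. If the root is projective, this is locally equivalent to $\Sigma^{-\frac{\bar\mu}2\mathbb H}X_{\delta+\bar\mu}$, where $\delta$ is the Frøyshov invariant and $\bar\mu$ is the Neumann–Siebenmann invariant.

Now $-\Sigma_h$ is $1/2$ surgery on the torus knot $T_{2,4h-1}$, which has $V_0=h$. By the surgery formula [OS11], $\delta(\Sigma_h)=h$. The reduced Floer homology has one summand of length $h$, and its other graded summands occur in pairs. So the root is projective, with $\delta+\bar\mu=h$, as required.

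## 3. Descent for smash powers

Let $E$ be a commutative $G$-ring spectrum and $A$ an associative $E$-algebra. Let $J$ be the fiber of the unit $E\to A$, and $J^r$ its $r$-th smash power over $E$.

**Lemma 3.1.** *Suppose that $X$ has an $A$-section. Then there is an $N\ge1$ with the following property. For all $n,r\ge1$, the obstruction $o_E(W)$ for $W=X^n\wedge S^{Nr\mathbb H}$ lifts to $\pi_0^G(J^r\wedge W\wedge T/S^0)$.*

*Proof.* The spectrum $T$ is the colimit of the spheres $L=S^{N\mathbb H}$. So for large $N$ there is a section $q$ of $X\wedge L$ whose image in $A\wedge X\wedge L$ agrees with the image of the given $A$-section. Form the pullback
$$\begin{array}{ccc}P&\xrightarrow{\ \phi\ }&S^0\\ \downarrow&&\ \downarrow{\scriptstyle q}\\ X&\longrightarrow&X\wedge L.\end{array}$$
Then $\phi\wedge T$ is an equivalence, and $A\wedge\phi$ is a split surjection of left $A$-modules.

For a cubical diagram $\mathcal W$ indexed by $\{0,1\}^n$, let $F_r\mathcal W$ be the homotopy colimit over the vertices with at most $r$ coordinates equal to $1$. The $n$-th smash power of an arrow is such a diagram. Put $Z_r=F_r(\phi^n)$. The square above gives a map
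$$Z_r\longrightarrow X^n\wedge F_r\big((S^0\to L)^n\big)=X^n\wedge\bigcup_{|I|\le r}S^{\mathbb R^I\otimes\mathbb H^N},$$
where $I$ runs over subsets of $\{1,\dots,n\}$.

A Vandermonde matrix $\mathbb R^n\to\mathbb R^r$ is injective on each of these $\mathbb R^I$. It therefore maps the union to $L^r$, and we obtain a map $Z_r\to W$. We also have the map $Z_r\to S^0$ to the last vertex of the cube. Both become equivalences after smashing with $T$. They give the same equivalence, as one checks on the first vertex $P^n$.

Let $C_r$ be the cofiber of $Z_r\to S^0$. It follows that the obstruction for $W$ factors as
$$S^0\to C_0\to C_1\to\dots\to C_r\to W\wedge T/S^0.$$

We claim that each map $A\wedge C_i\to A\wedge C_{i+1}$ is null. Let $P'$ be the fiber of $\phi$. After smashing with $A$, the arrow $\phi$ becomes the sum of the identity of $S^0$ and the arrow $P'\to0$. Apply this to one factor at a time. The cube $A\wedge\phi^n$ then splits into the constant cube and cubes of the form $(P'\to0)\wedge\mathcal W$. The constant cube does not contribute to $C_i$. For the others,
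$$F_i\big((P'\to0)\wedge\mathcal W\big)=P'\wedge\big(F_i\mathcal W/F_{i-1}\mathcal W\big).$$
The map to the next stage factors through $P'\wedge(F_i\mathcal W/F_i\mathcal W)=0$. This proves the claim.

Therefore each $E\wedge C_i\to E\wedge C_{i+1}$ lifts to an $E$-linear map into $J\wedge C_{i+1}$. Composing the $r$ lifts proves the lemma. ∎

We will use the Hopkins–Smith form of the nilpotence theorem [DHS88]; see [Mat18] for a proof. Take $E=S^0$ and $A=MU$, non-equivariantly. Let $e(k)$ be the least $r$ for which $J^r\to S^0\to\tau_{\le k}S^0$ is null. Then
$$e(k)=o(k).\tag{3.1}$$
The integral statement follows from the $p$-local ones, since at a prime $p$ connectivity alone gives the bound $k/(2p-3)+1$.

**Proposition 3.2.** *Let $X$ be a $G$-spectrum of type SWF.*

*(a) Suppose $E$ lies in the thick subcategory of $E$-modules generated by the $A$-modules. If $X$ is $A$-positive, then it is $E$-positive.*

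*(b) If $X$ is $MU$-positive, where $G$ acts trivially on $MU$, then it is $S^0$-positive.*

*Proof.* Choose $m$ so that $X'=X^m\wedge S^{-\mathbb H}$ has a section over $A$, respectively $MU$, and apply Lemma 3.1 to $X'$. We have $W=X^{mn}\wedge S^{(Nr-n)\mathbb H}$. So it suffices to make the obstruction vanish for some $n>Nr$.

(a) Consider the modules $M$ such that $J^r\wedge_EM\to M$ is null for some $r$. They form a thick subcategory that contains the $A$-modules. Hence $J^r\to E$ is null for some $r$. Take $n=Nr+1$.

(b) By the Adams isomorphism, the obstruction lies in $\pi_0Z$, where $Z=\Sigma(S^{\tilde{\mathbb R}}\wedge W)_{hG}$. It lifts to $\pi_0(J^r\wedge Z)$. The spectrum $Z$ is $(-cn)$-connective, for a positive integer $c$ depending only on $X'$. Hence $\pi_0Z$ injects into $\pi_0(\tau_{\le cn}S^0\wedge Z)$, and the obstruction vanishes for $r=e(cn)$. By (3.1), we have $Nr<n$ when $n$ is large. ∎

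## 4. The homomorphisms $\delta_v$

In this section $\Gamma$ is $S^1$ or $C_4$. We identify $C_4=\langle j\rangle$ with the fourth roots of unity, so that $\Gamma$ lies in a circle in both cases. Write $\mathbb C_m$ for the representation of that circle of weight $m$, and $\mathbb C=\mathbb C_1$. As a real representation of $\Gamma$, we have $\mathbb H\cong\mathbb C^2$. For $\Gamma=C_4$ we also have $\tilde{\mathbb R}^2\cong\mathbb C_2$.

### 4.1. Borel bordism

Let $MUP$ be periodic complex bordism, with $\pi_0MUP=\mathbb L$. From now on, $E$ denotes the Borel theory associated to $MUP$, for whichever group is being considered. Put $R=E^{S^1}$, so that $\pi_0R=\mathbb L[[x]]$. Under the Thom isomorphism, $S^0\to S^{\mathbb C_m}$ induces multiplication by $[m](x)$.

For a $\Gamma$-spectrum $X$, let $M(X)=(E\wedge X)^\Gamma$. This is a lax monoidal functor to $R$-modules, and $M(X\wedge T)=M(X)[1/x]$. For $\Gamma=C_4$, the module $M(S^0)$ is the cofiber $R/[4](x)$.

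The spheres $S^{\mathbb C_m}$ generate the finite $S^1$-spectra as a thick subcategory. So for a finite $S^1$-spectrum $W$, the $R$-module $(E\wedge W)^{S^1}$ is perfect. Moreover, for every $E$-module $Q$,
$$Q^{S^1}\wedge_R(E\wedge W)^{S^1}\simeq(Q\wedge W)^{S^1}.\tag{4.1}$$
Coinduction from $\Gamma$ to $S^1$ preserves finiteness. Hence $M(X)$ is perfect when $X$ is finite.

The next lemma is our substitute for the Künneth formula.

**Lemma 4.1.1.** *Let $X$ be a $\Gamma$-spectrum of type SWF. There is a $c\ge0$ such that, for all $n$, the element $x^c$ is in the image of the product map*
$$\pi_0\big(M(X^n)\wedge_RM(DX^n)\big)\longrightarrow\pi_0M(T).$$

*Proof.* The coevaluation gives a class $\eta\in\pi_0M(X^n\wedge DX^n)$ that maps to $1$. For $\Gamma=S^1$ we conclude by (4.1), with $c=0$.

Let $\Gamma=C_4$. Its generator acts on each $C_4$-spectrum $Z$ by a natural automorphism $g_Z$, and $g_{Z\wedge Z'}=g_Z\wedge g_{Z'}$. The circle has one free $C_4$-cell in each of the dimensions $0$ and $1$. So coinducing $Z$ to $S^1$ and restricting back gives the fiber of $1-g_Z$. Applying (4.1) to coinduced spectra, we get a fiber sequence
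$$M(X^n)\wedge_RM(DX^n)\longrightarrow M(X^n\wedge DX^n)\xrightarrow{\,1\wedge(1-g)\,}M(X^n\wedge DX^n),$$
whose first map is the product.

We have $g_T=1$, because $[T,T]=[S^0,T]$. Hence $1-g_{DX}$ vanishes after smashing with $T$. Since $DX$ is finite, its composite with $DX\to DX\wedge S^{c\mathbb C}$ vanishes for some $c$. The same $c$ works for every power of $DX$, because
$$1-g^{\wedge n}=\sum_{i=1}^n g^{\wedge(i-1)}\wedge(1-g)\wedge1^{\wedge(n-i)}.$$
So $x^c\eta$ lifts to the fiber. ∎

### 4.2. Changing coefficients

Let $B=\mathbb L[x][t_1,t_2,\dots]/(f_1,f_2,\dots)$ be a finite or countable presentation of a commutative $\mathbb L[x]$-algebra, with all $f_i\ne0$. Let $R[t]$ be the monoid algebra over $R$ of the free commutative monoid on the $t_i$. It is a commutative ring spectrum whose homotopy ring is an even domain. By [Ang08, Section 3], each cofiber $R[t]/f_i$ admits the structure of an associative $R[t]$-algebra. Choose such structures, and let $K$ be the smash product of these algebras over $R[t]$.

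We call $K$ a *Koszul algebra* for $B$. There is a ring map $B\to\pi_0K$. We do not assume that the $f_i$ form a regular sequence.

A *section of $X$ over $B$* is a $(K\wedge_RE)$-section. Equivalently, it is a class in $\pi_0(K\wedge_RM(X))$ that maps to $1\in\pi_0(K\wedge_RM(T))$.

**Lemma 4.2.1.** *Let $K$ and $K'$ be Koszul algebras for $B$ and $B'$, with the first presentation finite. If there is a homomorphism $B\to B'$ of $\mathbb L[x]$-algebras, then there is a unit-preserving map of $R$-modules $K\to K'$.*

*Proof.* Lift the image of $t_i$ to a polynomial $\psi_i(t')$. Enlarge the presentation of $B'$ by the variables $t_i$ and the relations $t_i-\psi_i$. The resulting algebra $K''$ is equivalent to $K'$. It is also an $R[t]$-algebra in which each $f_i$ vanishes. Its unit therefore extends over each $R[t]/f_i$. Multiply these extensions. ∎

An infinite Koszul algebra is a colimit of finite ones. So a section over $B$ comes from a section over some finitely presented algebra mapping to $B$. Together with the lemma, this shows that the existence of a section depends only on $B$, and that it is preserved by homomorphisms $B\to B'$.

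### 4.3. Valuation rings

Let $\mathcal V$ be a countable $\mathbb L[x]$-algebra that is a valuation ring, of any rank, with algebraically closed fraction field. Assume that $x$ is neither zero nor a unit in $\mathcal V$. The $x$-adic completion $\hat{\mathcal V}$ is a valuation ring with fraction field $\hat{\mathcal V}[1/x]$. The formula
$$v(f)=\sup\{a/b:\ x^a\text{ divides }f^b\}$$
defines a real valuation on it, with $v(x)=1$. If $v(f)<v(g)$, then $f$ divides $g$.

**Lemma 4.3.1.** *There is a Koszul algebra for $\mathcal V$ whose $x$-completion $\mathcal O$ has $\pi_0\mathcal O=\hat{\mathcal V}$ and $\pi_1\mathcal O=0$.*

*Proof.* By de Jong [dJ96], an integral affine scheme of finite type over $\mathbb Z$ has a regular alteration. Apply this to a finitely generated subring of $\mathcal V$. The function field of the alteration embeds in the fraction field of $\mathcal V$. By the valuative criterion of properness, the subring is contained in a regular finitely generated subring of $\mathcal V$. (Compare [AD21].)

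We construct regular finitely generated rings $B_0=\mathbb Z\to B_1\to\cdots$ with colimit $\mathcal V$. Given $B_i$, choose a regular finitely generated $B'\subset\mathcal V$ that contains the image of $B_i$ and the $i$-th element of $\mathcal V$. Choose a surjection $B_i[t]\to B'$ from a polynomial ring in finitely many variables. Both rings are regular, so the kernel is locally generated by a regular sequence. Hence there is a $g\in B_i[t]$, mapping to a unit of $\mathcal V$, such that $B_{i+1}=B'[1/g]$ is the quotient of $B_i[t,t']$ by a regular sequence starting with $gt'-1$.

This presents $\mathcal V$ over $\mathbb Z$ by a regular sequence. The ring $\mathbb L[x]$ is polynomial. Adding one relation to specify the image of each of its generators, we get a regular presentation over $\mathbb L[x]$. Let $K$ be a Koszul algebra for it.

The rings $\mathbb L[x]$ and $\mathbb L[[x]]$ agree modulo $x^k$, and $x^k$ is not a zero divisor in $\mathcal V$. So the Koszul spectral sequence for $K/x^k$ collapses. It gives $\mathcal V/x^k$ in even degrees and zero in odd degrees. Pass to the limit over $k$. ∎

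Obstructions lie in $x$-torsion modules. So sections over $\mathcal V$ can be tested with $\mathcal O$ in place of $K$.

Every perfect left or right $\mathcal O$-module is a finite sum of shifts of $\mathcal O$ and of modules $\mathcal O/f$ with $f\neq0$. Indeed, valuation rings are coherent, so its homotopy groups are finitely presented. They are therefore sums of cyclic modules, and each cyclic summand is realized by a map from a shift of $\mathcal O$ or $\mathcal O/f$.

### 4.4. Additivity

Call $\mathcal V$ *admissible* if $\Gamma=S^1$, or if $\Gamma=C_4$ and $[4](x)=0$ in $\hat{\mathcal V}$. Then $v$ restricts to a place.

Every place arises in this way. Extend $v$ to an algebraic closure of the fraction field of $\mathbb L[x]/v^{-1}(\infty)$, and take its valuation ring $\mathcal V_v$.

For admissible $\mathcal V$, define
$$\delta_{\mathcal V}(X)=\sup\{k/n:\ n\geq1,\ X^n\wedge S^{-k\mathbb C}\text{ has a section over }\mathcal V\}.$$

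**Proposition 4.4.1.** *The function $\delta_{\mathcal V}$ is finite, additive under smash products, and monotone under local maps. It satisfies $\delta_{\mathcal V}(S^{\mathbb C})=1$, and it depends only on the place.*

*Proof.* Let $\Lambda=\mathcal O\wedge_RM(S^0)$. Then $\pi_0\Lambda=\hat{\mathcal V}$. The group $\pi_1\Lambda$ is zero for $\Gamma=S^1$. For $\Gamma=C_4$ it is free on one generator $\epsilon$, which commutes with $\hat{\mathcal V}$.

Let $I(X)$ be the image of $\pi_0(\mathcal O\wedge_RM(X))$ in $\pi_0\Lambda[1/x]=\hat{\mathcal V}[1/x]$. It is nonzero and finitely generated, so it has a single generator $u_X$. Put $d(X)=-v(u_X)$.

The function $d$ is monotone and superadditive. It satisfies $d(S^0)=0$ and $d(X\wedge S^{\mathbb C})=d(X)+1$. A section exists if $d(X)>0$, and only if $d(X)\ge0$. The evaluation map gives $d(X^n)+d(DX^n)\le0$. By Fekete's lemma,
$$\delta_{\mathcal V}(X)=\lim_{n\to\infty} d(X^n)/n.$$
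This is finite, monotone and superadditive, and $\delta_{\mathcal V}(X)+\delta_{\mathcal V}(DX)\le0$.

To prove additivity, it suffices to bound $d(X^n)+d(DX^n)$ from below, independently of $n$. Split the right module $M(X^n)\wedge_R\mathcal O$ and the left module $\mathcal O\wedge_RM(DX^n)$ as in Section 4.3. Each becomes $\Lambda[1/x]$ after inverting $x$. So each has one even free summand, with generators mapping to $u=u_{X^n}$ and $u'=u_{DX^n}$. For $\Gamma=C_4$, each also has one odd free summand, with generators mapping to elements $w\epsilon$ and $w'\epsilon$.

The torsion summands contribute nothing after inverting $x$. Hence Lemma 4.1.1 gives
$$x^c=\alpha\,uu'+\beta\,ww'\epsilon^2,\qquad\alpha,\beta\in\hat{\mathcal V},$$
where periodicity is used to regard $\epsilon^2$ as an element of $\hat{\mathcal V}$.

If $\Gamma=S^1$ or $\epsilon^2=0$, we get $v(uu')\le c$. Otherwise, multiplication by $\epsilon$ shows that $w\epsilon^2\in I(X^n)$ and $w'\epsilon^2\in I(DX^n)$. Then $v(ww'\epsilon^2)\ge v(uu')-v(\epsilon^2)$, so $v(uu')\le c+v(\epsilon^2)$. In both cases we have the required bound.

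A homomorphism $\mathcal V\to\mathcal V'$ of admissible algebras gives $\delta_{\mathcal V}\le\delta_{\mathcal V'}$. Applying this to duals, we get equality. Now let $\bar{\mathcal V}$ be the ring $\{v\ge0\}$ in the fraction field of $\mathcal V/\bigcap_kx^k\mathcal V$. This field is algebraically closed, so $\bar{\mathcal V}$ is admissible. It receives a homomorphism from $\mathcal V$. It also receives one from $\mathcal V_v$, because the extensions of a valuation to an algebraic closure are conjugate. Hence $\delta_{\mathcal V}=\delta_{\mathcal V_v}$. ∎

We write $\delta_v$ for this function. For a $G$-spectrum $X$ of type SWF, we define $\delta_v(X)$ by restricting to $\Gamma$, and we set $\delta_v(\Sigma^{r\mathbb H}X)=\delta_v(X)+2r$. Finally, $\delta_v(Y)=\delta_v(\operatorname{SWF}(Y))$.

**Remark 4.4.2.** Take $\Gamma=S^1$, and let $v$ be the $x$-adic valuation on $\mathbb Q[x]$ with the additive law. Sections over $\mathbb Q[x]$ are sections in rational Borel homology. So $\delta_v\ge\delta$, where $\delta$ is the Frøyshov invariant of the spectrum. Both are additive, so they are equal. By [LM18], this is the negative of Kronheimer and Mrowka's Frøyshov invariant.

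### 4.5. Slopes

Write $\chi=[2](x)$.

**Lemma 4.5.1.** *The set of slopes is $[1,\infty]$. If there is a map $X\to S^{q\tilde{\mathbb R}}\wedge X'$ of level $q$, then $\delta_v(X)\le\delta_v(X')+s_vq$.*

*Proof.* Suppose $s_v<\infty$, so that $\Gamma=C_4$ and $\chi\ne0$. The equation $[2](\chi)=0$ shows that $v(2)\ge v(\chi)$. Thus $v(2x)>v(\chi)$. Since $\chi\equiv2x\pmod{x^2}$, we get $v(\chi)\ge2$.

Conversely, fix a real $s\ge1$. Give $\mathbb Q(i)(w)$ the 2-adic Gauss valuation with $v(i-1)=2s-1$ and $v(w)=2s-2$. Take the formal group law $y+z+wyz$ and the point $x=(i-1)/w$. Then $v(x)=1$, $[4](x)=0$ and $\chi=-2/w$. This place has slope $s$, and it defines $\Upsilon_s$.

For the inequality we may assume $s_v<\infty$. The $2n$-th smash power of the map gives $\chi^{nq}I(X^{2n})\subset I(X'^{\,2n})$. Take valuations, divide by $2n$, and let $n\to\infty$. ∎

**Proposition 4.5.2.** *For every place, $\delta_v(X_h)=\min(h,s_v)$.*

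*Proof.* For $\Gamma=S^1$ there are local maps $S^{h\mathbb C}\to X_h\to S^{h\mathbb C}$, so $\delta_v(X_h)=h$.

Let $\Gamma=C_4$. Then $X_h$ is the one-point compactification of
$$\mathcal C=(\{\pm1\}\times\mathbb C^h)\big/\big((1,0)\sim(-1,0)\big),$$
with the generator acting by $(e,z)\mapsto(-e,iz)$. Projection to $\mathbb C^h$ gives $\delta_v(X_h)\le h$, and $\pi$ gives $\delta_v(X_h)\le s_v$.

For the reverse inequality, fix $n$ and let $0\le l<n$. View $\mathbb C_2^{\,n-l}=\tilde{\mathbb R}^{2(n-l)}$ as the space of real polynomials $y$ of degree less than $2(n-l)$. View $\mathbb C^{2hl}$ as the space of $\mathbb C^h$-valued polynomials $z$ of degree less than $2l$. If $y$ and $z$ are nonzero, then $yz$ cannot vanish at all of $1,\dots,2n$. So the formula
$$(y,z)\longmapsto\big(\operatorname{sign}y(k),\ |y(k)|\,z(k)\big)_{k=1}^{2n}\in\mathcal C^{2n}$$
defines a proper map on $\{|y|=1\}$. We obtain $C_4$-maps
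$$g_l:S(\mathbb C_2^{\,n-l})_+\wedge S^{2hl\mathbb C}\longrightarrow X_h^{2n}.$$
The maps $g_l$ and $g_{l+1}$ agree on their common domain. The map $g_0$ factors through the inclusion $S^0\to X_h^{2n}$.

By (4.1) and the Gysin sequence, $g_l$ defines a class in $\pi_0$ of $\mathcal O\wedge_RM(X_h^{2n})\wedge_RR/\chi^{n-l}$. Project $\mathcal O\wedge_RM(X_h^{2n})$ onto its even free summand. The inclusion of $S^0$ goes to an element $\alpha\in\hat{\mathcal V}$ with $v(\alpha)=d(X_h^{2n})$. The maps $g_l$ go to elements $\gamma_l\in\hat{\mathcal V}/\chi^{n-l}$ satisfying
$$\alpha\equiv\gamma_0\pmod{\chi^n},\qquad \gamma_l\equiv x^{2h}\gamma_{l+1}\pmod{\chi^{n-l-1}}.$$
Hence $\alpha\in(\chi,x^{2h})^{n-1}$. So $d(X_h^{2n})\ge2(n-1)\min(h,s_v)$, and the result follows. ∎

## 5. The valuative criterion

**Lemma 5.1.** *Let $\Gamma$ be $S^1$ or $C_4$, and let $X$ be a $\Gamma$-spectrum of type SWF. Suppose $\delta_v(X)>0$ for all places with group $\Gamma$. Then there is an associative $E$-algebra $A_\Gamma$ such that $X$ is $A_\Gamma$-positive and $E$ lies in the thick subcategory generated by the $A_\Gamma$-modules.*

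*Proof.* Call a finitely presented $\mathbb L[x]$-algebra *good* if $X$ is positive over it. Let $\mathcal I$ be the thick subcategory of $R$-modules generated by all modules over finite Koszul algebras of good algebras. It is closed under smashing with any $R$-module. In particular, if it contains an algebra, then it contains all modules over that algebra.

It suffices to show that $R\in\mathcal I$. Only finitely many Koszul algebras are then needed to generate $R$, and we can take $A_\Gamma$ to be their product, smashed over $R$ with $E$.

Call a finitely presented algebra $B$ *bad* if its Koszul algebra $K$ is not in $\mathcal I$. If $B\to B'$ is a homomorphism, then $K'$ is a retract of $K\wedge_RK'$, by Lemma 4.2.1. So if $B'$ is bad, then $B$ is bad. This also shows that badness is independent of the presentation. A good algebra is not bad, and neither is the zero algebra.

Let $B$ be bad. We claim the following.

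1. If $f\in B[t]$ is monic of positive degree, then $B[t]/f$ is bad.
2. If $fg=0$ in $B$, then $B/f$ or $B/g$ is bad.
3. For nonzero $f,g\in B$, one of $B[t]/(gt-f)$ and $B[t]/(ft-g)$ is bad.

In (1), $K$ is a retract of $K[t]/f$. In (2), $K$ is a retract of $K/fg$, which is an extension of $K/f$ and $K/g$.

For (3), consider the map $gt-f$ on $\bigvee_{i\in\mathbb Z}Kt^i$, and its two restrictions
$$\bigvee_{i\ge0}Kt^i\to\bigvee_{i\ge0}Kt^i,\qquad\bigvee_{i<0}Kt^i\to\bigvee_{i\le0}Kt^i.$$
Call the three cofibers $K_0$, $K_+$ and $K_-$. The last two are Koszul algebras for the two algebras in (3), and $K_0$ is a $K_+$-module. The fiber of $K_+\vee K_-\to K_0$ is $K$. This proves (3).

Now suppose that $\mathbb L[x]$ is bad. All our algebras are countable. So we can build a sequence of bad algebras $\mathbb L[x]\to B_1\to B_2\to\cdots$ in which every instance of (1), (2) and (3) arising at some stage is treated at a later stage. The colimit $\mathcal V$ is nonzero. It is a domain by (2) and a valuation ring by (3). Its fraction field is algebraically closed by (1).

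We check that $X$ is positive over $\mathcal V$. Let $K$ be a Koszul algebra for $\mathcal V$.

- If $x$ is a unit in $\mathcal V$, then all obstruction groups vanish.
- If $x=0$, then $K\wedge_RM(T)=0$, so zero is a section.
- If $x$ is neither and $\mathcal V$ is not admissible, then $[4](x)$ is invertible in $\hat{\mathcal V}[1/x]$. So $\mathcal O\wedge_RM(T)=0$, and again zero is a section.
- If $\mathcal V$ is admissible, then $\delta_{\mathcal V}(X)>0$, by Proposition 4.4.1 and the hypothesis.

Therefore some good algebra maps to $\mathcal V$. Being finitely presented, it maps to some $B_i$, so it is bad. This is a contradiction. ∎

**Proposition 5.2.** *A $G$-spectrum $X$ of type SWF is $S^0$-positive if and only if $\delta_v(X)>0$ for every place $v$.*

*Proof.* The condition is necessary by Proposition 4.4.1. For the converse, let $A$ be the product of the coinductions to $G$ of the algebras $A_{S^1}$ and $A_{C_4}$. Then $X$ is $A$-positive.

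Let $\mathcal T$ be the thick subcategory of $E$-modules generated by the $A$-modules. By Lemma 5.1, it contains $F(G/\Gamma_+,E)$ for $\Gamma=S^1$ and $\Gamma=C_4$. It also contains this object for $\Gamma=\{\pm1\}$, which is a module over either of the first two.

Every isotropy group of $G$ on the complex projective line $\mathbb P(\mathbb H)$ is conjugate to one of these three. Hence $F(\mathbb P(\mathbb H)_+,E)\in\mathcal T$. By the projective bundle theorem, this module has $E$ as a retract. Proposition 3.2(a) now shows that $X$ is $E$-positive.

We have $E\wedge EG_+\simeq MUP\wedge EG_+$, and $MU$ is a unit-preserving retract of $MUP$. So $o_E$ vanishes only if $o_{MU}$ does. Thus $X$ is $MU$-positive, and Proposition 3.2(b) applies. ∎

## 6. Intersection forms of spin four-manifolds

We now prove the statements from Section 1.2.

*Proof of Theorem 1.2.1.* Part (a) follows from Lemma 4.5.1 applied to (2.1). In particular, $\delta_v$ is a homology cobordism invariant. It is additive by Proposition 4.4.1. Part (c) follows from (2.2), Lemma 4.5.1 and Proposition 4.5.2. The first assertion of (b) is again Lemma 4.5.1.

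For the converse in (b), note that there are local maps to and from $\operatorname{SWF}(Y)$ with fixed spheres at the other end. So $|\delta_v(Y)|\le C$, with $C$ independent of $v$. Choose an integer $h>|p|+C$, and put
$$X=\big(\operatorname{SWF}(Y)\wedge X_h^q\big)^2\wedge S^{-p\mathbb H}.$$
This is a $G$-spectrum of type SWF, and for every $v$ we have
$$\delta_v(X)=2\big(\delta_v(Y)+q\min(h,s_v)-p\big)>0.$$
By Proposition 5.2, some power $X^m$ has a section. Composing with $\pi^{\wedge2mq}$ gives a map
$$S^{mp\mathbb H}\longrightarrow\Sigma^{2mq\tilde{\mathbb R}}\operatorname{SWF}(Y)^{2m}$$
of level $2mq$. So $(np,nq)$ is allowed for $\#^nY$, with $n=2m$. ∎

*Proof of Theorem 1.2.2.* The main theorem of [HLSX22] says that, for $k\ge2$, the stated inequalities hold exactly when the inclusion $S^0\to S^{q\tilde{\mathbb R}}$ extends to a stable $G$-map $S^{k\mathbb H}\to S^{q\tilde{\mathbb R}}$.

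Suppose the four-manifold exists. Composing its Bauer–Furuta map with the local map gives a map $S^{k\mathbb H}\to S^{q\tilde{\mathbb R}}$ of level $q$. Its restriction to $S^0$ is the inclusion, because $\pi_0^G(S^{q\tilde{\mathbb R}}\wedge EG_+)=0$. So the inequalities hold.

Conversely, suppose they hold, and put $h=2k$. Non-equivariantly, $X_h\simeq S^1\vee S^{2h}\vee S^{2h}$, and $\pi$ is the projection onto $S^1$. So the stable fiber of $\pi^{\wedge q}$ is $(2h+q-2)$-connected. The sphere $S(\mathbb H^k)$ is built from free cells $G\times D^i$ with $i\le4k-2$. Hence $\pi^{\wedge q}$ is injective on stable maps out of $S(\mathbb H^k)_+$.

By hypothesis, the composite
$$S(\mathbb H^k)_+\to S^0\to X_h^q\to S^{q\tilde{\mathbb R}}$$
is null. So the composite of the first two maps is null. This gives a local map $S^{k\mathbb H}\to X_h^q$.

Attach two-handles to $B^4$ along $T_{2,4h-1}$ with framing $0$ and along a meridian with framing $-2$. The result is simply connected, with form $H$ and boundary $-\Sigma_h$. Take the boundary sum of $q$ copies of it with $2k$ copies of the $-E_8$ plumbing. This has the required form. By (2.2), the Floer spectrum of its boundary is locally equivalent to $S^{k\mathbb H}\wedge DX_h^q$, which we have just shown has a local map to $S^0$. ∎

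*Proof of Corollary 1.2.3.* Apply the assumed inequality to the manifolds of Theorem 1.2.2 with $q=2k+4$. By monotonicity,
$$f(S^3)\ge2k-c(2k+4)-C$$
for all $k\ge2$. Hence $c\ge1$. ∎

*Proof of Corollary 1.2.4.* Let $p/m<\inf_v\delta_v(Y)$, with $m>0$. Every $\delta_v$ is positive on the class $m[Y]-p[\Sigma(2,3,5)]$. By Theorem 1.2.1(b), the pair $(0,0)$ is allowed for a positive multiple of this class. Monotonicity gives $f(Y)\ge p/m$. Thus $f\ge\inf_v\delta_v$ on $\Theta$.

Now fix $Y_1,\dots,Y_r$. The vectors $(\delta_v(Y_i))_i$ form a bounded subset of $\mathbb R^r$. If $(f(Y_i))_i$ were outside its closed convex hull, an integral linear functional would strictly separate them. That functional gives a class on which $f<\inf_v\delta_v$, a contradiction. ∎

*Proof of Corollary 1.2.5.* An embedded homology sphere $Y$ cuts $\#^m(S^2\times S^2)$ into spin pieces bounded by $Y$ and $-Y$. Each has $\sigma\le b^+\le m$. By Theorem 1.2.1(a),
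$$|\Upsilon_s(Y)|\le(s+\tfrac18)\,m.$$
By part (c), $\Upsilon_s(Y)=\sum_hn_h\min(h,s)$. With the convention $\Upsilon_0=0$, we obtain
$$n_h=2\Upsilon_h(Y)-\Upsilon_{h-1}(Y)-\Upsilon_{h+1}(Y).$$
Therefore $|n_h|\le(4h+1)m$. ∎

## References

- [Ang08] V. Angeltveit, *Topological Hochschild homology and cohomology of $A_\infty$ ring spectra*, Geom. Topol. 12 (2008).
- [AD21] B. Antieau and R. Datta, *Valuation rings are derived splinters*, Math. Z. 299 (2021).
- [Bau12] S. Bauer, *Intersection forms of spin four-manifolds*, preprint (2012).
- [BS17] B. Bhatt and P. Scholze, *Projectivity of the Witt vector affine Grassmannian*, Invent. Math. 209 (2017).
- [DSS] I. Dai, H. Sasahira and M. Stoffregen, *Lattice homology and Seiberg–Witten Floer spectra*, arXiv:2309.01253.
- [dJ96] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).
- [DHS88] E. Devinatz, M. Hopkins and J. Smith, *Nilpotence and stable homotopy theory I*, Ann. of Math. 128 (1988).
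- [Fur01] M. Furuta, *Monopole equation and the 11/8-conjecture*, Math. Res. Lett. 8 (2001).
- [FKMM] M. Furuta, Y. Kametani, H. Matsue and N. Minami, *Homotopy theoretical considerations of the Bauer–Furuta stable homotopy Seiberg–Witten invariants*, arXiv:0903.4462.
- [Hak26] E. Hakamada, *On intersection forms of spin 4-manifolds with AR homology sphere boundary*, arXiv:2609.35931.
- [HLSX22] M. Hopkins, J. Lin, X. D. Shi and Z. Xu, *Intersection forms of spin 4-manifolds and the Pin(2)-equivariant Mahowald invariant*, Comm. Amer. Math. Soc. 2 (2022).
- [KM21] P. Kronheimer and T. Mrowka, *Instantons and some concordance invariants of knots*, J. Lond. Math. Soc. 104 (2021).
- [LMS86] L. G. Lewis, J. P. May and M. Steinberger, *Equivariant stable homotopy theory*, Lecture Notes in Math. 1213 (1986).
- [LM18] T. Lidman and C. Manolescu, *The equivalence of two Seiberg–Witten Floer homologies*, Astérisque 399 (2018).
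- [Lin15] J. Lin, *Pin(2)-equivariant KO-theory and intersection forms of spin 4-manifolds*, Algebr. Geom. Topol. 15 (2015).
- [Man03] C. Manolescu, *Seiberg–Witten–Floer stable homotopy type of three-manifolds with $b_1=0$*, Geom. Topol. 7 (2003).
- [Man14] C. Manolescu, *On the intersection forms of spin four-manifolds with boundary*, Math. Ann. 359 (2014).
- [Man16] C. Manolescu, *Pin(2)-equivariant Seiberg–Witten Floer homology and the triangulation conjecture*, J. Amer. Math. Soc. 29 (2016).
- [Mat18] A. Mathew, *Examples of descent up to nilpotence*, arXiv:1701.01528.
- [MNN17] A. Mathew, N. Naumann and J. Noel, *Nilpotence and descent in equivariant stable homotopy theory*, Adv. Math. 305 (2017).
- [OAI26] OpenAI, *Filtered products and boundary-preserving compression in complex cobordism*, preprint (2026), github.com/openai/math.
- [OS11] P. Ozsváth and Z. Szabó, *Knot Floer homology and rational surgeries*, Algebr. Geom. Topol. 11 (2011).
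- [Sto20] M. Stoffregen, *Pin(2)-equivariant Seiberg–Witten Floer homology of Seifert fibrations*, Compos. Math. 156 (2020).
- [Str88] V. Strassen, *The asymptotic spectrum of tensors*, J. Reine Angew. Math. 384 (1988).
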